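\documentclass{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\bf E}}
\renewcommand{\P}{{\bf P}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Leb}{\operatorname{Leb}}

\title{Super-rough winding of lattice dimers with random weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study lozenge tilings of the $L\times L$ torus in which the lozenges of one
orientation carry independent Gamma weights. The theory of Cardy and Ostlund
predicts that disorder makes the height function super-rough: a length scale
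$\ell$ should contribute order $\log\ell$ to its variance, instead of a
constant.

We prove the lower bound in this prediction at the scale of the torus. Near
every non-extremal tilt, and on average over the magnetic field, the height
change around the torus has variance at least $c\log L$.

The proof rests on an exact formula for the law of the random spectral curve.
We deduce from it that the holes of the amoeba have areas which are locally
independent and exponentially distributed.
\medskip

\noindent{\bf R\'esum\'e.} Pour les pavages par losanges d'un tore de
c\^ot\'e $L$, avec des poids ind\'ependants de loi Gamma, la variation de la
hauteur autour du tore a une variance d'ordre au moins $\log L$, en moyenne sur
le champ magn\'etique. La preuve repose sur la loi exacte des aires des trous
de l'amibe.
\end{abstract}

\maketitle

\section{Introduction}

A {\bf lozenge tiling} of the $L\times L$ torus is a perfect matching of the
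honeycomb graph $\cH_L$. This graph has black vertices $(x,0)$ and white
vertices $(x,1)$, for $x\in(\Z/L\Z)^2$. An edge of {\bf type $0$} joins $(x,0)$
to $(x,1)$, and an edge of {\bf type $i$}, for $i=1,2$, joins $(x+e_i,0)$ to
$(x,1)$. A matching contains $LW_i$ edges of type $i$, where $W=(W_1,W_2)$ is an
integer point of $L\Delta$ and
$$\Delta=\{s\in\R^2: s_1\ge0,\ s_2\ge0,\ s_1+s_2\le1\}.$$
We call $W$ the {\bf winding} and $W/L$ the {\bf tilt}. Up to a fixed affine
map, $W$ is the change of the height function along the two cycles of the torus.

Fix $\theta>0$. Give the edge of type $0$ at $x$ the weight $a_x$, where the
$a_x$ are independent with density $a^{\theta-1}e^{-a}/\Gamma(\theta)$. Give
every edge of type $i$ the weight $e^{B_i}$, where $B\in\R^2$ is the {\bf
magnetic field}. We write $\langle\,\cdot\,\rangle_B$ for the average over
matchings, weighted by the product of their edge weights. The symbols $\P$, $\E$
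and $\Var$ refer to the $a_x$, and the variance of a vector is the trace of its
covariance. In section \ref{variance} we prove:

\begin{thm}\label{main}
Let $D$ be an open disc whose closure lies in the interior of $\Delta$, and let
$O_L=\{B\in\R^2: \E\langle W\rangle_B\in LD\}$. There is a constant
$c=c(\theta,D)>0$ such that for all large $L$,
$$\int_{O_L}\Var\langle W\rangle_B\,dB\ \ge\ c\log L.$$
\end{thm}

The sets $O_L$ stay in a bounded region, so the average of the variance over
$O_L$ is at least of order $\log L$. The thermal variance
$\langle|W-\langle W\rangle_B|^2\rangle_B$ has bounded integral over $O_L$ (see
section \ref{charpoly}), so the divergence comes entirely from the disorder.
The theorem holds for every $\theta$, that is, however weak the disorder is.

Kenyon \cite{K} showed that for uniform lozenge tilings of the plane the height
difference across a distance $n$ has variance $\frac9{\pi^2}\log n+O(1)$. Each
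dyadic scale contributes a constant. The same picture holds in the liquid phase
for all periodic weights \cite{KOS}, and it underlies the Gaussian free field
limits, now known for polygonal domains \cite{Hu}. The winding measures the
contribution of a single scale, the largest. Accordingly, for periodic weights
$W$ has fluctuations of order one \cite{BdT,KSW}.

For independent random weights, the renormalization theory of Cardy and Ostlund
\cite{CO} and Toner and DiVincenzo \cite{TD} predicts a {\bf super-rough} phase.
There the scale $\ell$ contributes order $\log\ell$. The winding should then
have variance of order $\log L$, and a height difference in the plane variance
of order $\log^2n$. Simulations of dimers support this \cite{ZLH,PRLSW}.

The closest rigorous work is that of Duits and Van Peski \cite{DVP}. They found
that Gamma weights make the disordered Aztec diamond integrable, showed that its
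free energy has no phase transition, and proved $n^{2/3}$ fluctuations at the
turning points on the boundary. Weights which are random in one direction only
are treated in \cite{BPZ,MT}. Our model is a dense system of non-intersecting
copies of the log-gamma polymer of \cite{Sep}. To our knowledge Theorem
\ref{main} is the first proof of the super-rough divergence in the bulk of a
dimer model with independent weights. It does not settle the whole prediction:
we prove neither a matching upper bound nor the $\log^2n$ law in the plane, we
average over $B$, and we use the Gamma law in an essential way.
\medskip

The proof goes through the spectral curve. Its amoeba has one {\bf hole} for
each of the $g=(L-1)(L-2)/2$ interior integer points $p$ of $L\Delta$. Let $A_p$
be the area of this hole. Call the weights {\bf normalized} if they have been
divided by their geometric mean; this translates the amoeba and does not change
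the areas. For normalized weights, let $S$ be the total weight at $B=0$ of the
matchings with $W_1+W_2=L-1$. It is a function of the areas and of the products
of the weights along rows and columns.

\begin{thm}\label{law}
Given the products of the normalized weights along all rows and columns, the
vector $(A_p)$ has density proportional to $S^{-\theta L}$ with respect to
Lebesgue measure on $(0,\infty)^g$.
\end{thm}

The function $\log S$ turns out to be almost linear in any group of neighboring
areas. Such areas are therefore almost independent exponential variables
(Proposition \ref{local}). The surface tension $\sigma$ of the sample solves the
Monge--Amp\`ere equation
$$\det D^2\sigma=\pi^2+\sum_pA_p\delta_p .$$
So the right side contains a white noise, indexed by the tilt. In two dimensions
the gradient of the potential of a white noise has logarithmically divergent
variance, and this is the source of the $\log L$.

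Theorem \ref{law} combines the coordinates of Kenyon and Okounkov \cite{KO} on
Harnack curves with the integrable system of Goncharov and Kenyon \cite{GK}. The
idea of reading a product measure as a Gibbs state of an integrable system is
familiar from the Toda chain \cite{Sp}.

Section \ref{bkgd} states the known results that we use. In section \ref{areas}
we prove Theorem \ref{law}, and in section \ref{locstat} we derive the local
statistics of the areas. Section \ref{variance} transfers their fluctuations to
the winding.

\section{Background}\label{bkgd}

We write $\mathcal B(s,\rho)$ for the disc of center $s$ and radius $\rho$.
Positive constants $c,C$ may depend on $\theta$ and $D$, but not on $L$.

\subsection{The characteristic polynomial}\label{charpoly}
Let $Z_p$ be the total weight at $B=0$ of the matchings with winding $p$, and put
$$F(b)=\log\sum_pZ_pe^{b\cdot p},\qquad \bar F=\E F .$$
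Then $\langle W\rangle_B=\nabla F(LB)$ and the thermal covariance is $D^2F(LB)$.
Since $F$ is convex and $|\nabla F|\le L$, the integral of $\tr D^2F(LB)$ over a
bounded set of $B$ is bounded. Moreover
\begin{equation}\label{crude}
\big|F(b)-L\max(0,b_1,b_2)\big|\le L^2\log3+\sum_x|\log a_x| ,
\end{equation}
which shows that the sets $O_L$ are uniformly bounded.

After a choice of signs for $z$ and $w$, the Kasteleyn determinant is, up to
sign,
$$P(z,w)=\sum_p(-1)^{p_1p_2}Z_pz^{p_1}w^{p_2}$$
(see \cite{KOS}). Thus $e^{F(b)}$ is half of a signed sum of the four numbers
$P(\pm e^{b_1},\pm e^{b_2})$.

A {\bf zigzag} is a cycle which alternates between two edge types. Its weight is
the alternating product of its edge weights. There are three families of $L$
zigzags, and their weights determine the coefficients $Z_p$ with
$p\in\partial(L\Delta)$ up to a common factor. In our model, at $B=0$, the
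weights in two of the families are the row and column products of the $a_x$. In
the third family, made of types $1$ and $2$, they all equal $1$.

The edges of type $0$ between two consecutive zigzags of the third family form a
{\bf strip} $\{x_1+x_2=j\}$. Every matching uses $L-W_1-W_2$ edges of each
strip. Any choice of one edge in each strip extends to a unique matching, since
it removes one black and one white vertex from each zigzag. Hence
\begin{equation}\label{S}
S=\sum_{p_1+p_2=L-1}Z_p=\prod_{j\in\Z/L\Z}S_j,\qquad S_j=\sum_{x_1+x_2=j}a_x .
\end{equation}
Also $Z_p=\binom L{p_1}$ when $p_1+p_2=L$. With $\epsilon=(-1)^{L+1}$ it follows
that
\begin{equation}\label{top}
(\epsilon z)^{-L}P(z,\epsilon zu)=(1+u)^L+z^{-1}Q(u)+O(z^{-2}),\qquad |Q(-1)|=S,
\end{equation}
because all terms of the polynomial $Q$ have the same sign at $u=-1$.

\subsection{The amoeba}
The {\bf amoeba} is the image of the curve $\{P=0\}$ under
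$(z,w)\mapsto(\log|z|,\log|w|)$. The {\bf Ronkin function} $R(b)$ is the mean of
$\log|P|$ over the torus $|z|=e^{b_1}$, $|w|=e^{b_2}$. For any positive edge
weights on $\cH_L$ the curve is a Harnack curve, and the following facts hold
\cite{KOS,KO,MR}.

\begin{itemize}
\item[(A1)] Each such torus meets the curve in at most two points.
\item[(A2)] $R$ is convex and $C^1$, and $\nabla R\in W^{1,1}_{loc}$. It is
affine with slope $p$ on the hole $p$. If all holes are open, $\nabla R$ maps the
interior of the amoeba diffeomorphically onto the interior of $L\Delta$ minus its
integer points. There $\det D^2R=\pi^{-2}$, and
$\pi(\partial_2R,-\partial_1R)$ equals $(\arg z,\arg w)$ on one half of the
curve, up to additive constants.
\item[(A3)] The boundary coefficients and the areas $A\in[0,\infty)^g$ are global
continuous coordinates on the space of Harnack curves. Coinciding points at
infinity are allowed. For fixed boundary coefficients the curve depends smoothly
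on $A\in(0,\infty)^g$.
\end{itemize}

Let $\sigma$ be the Legendre transform of $R$. It is convex and continuous on
$L\Delta$. Its boundary values depend only on the boundary coefficients, and at
a corner $p$ it equals $-\log Z_p$. By (A2) its Monge--Amp\`ere measure is
$\mu=\pi^2\Leb+\sum_pA_p\delta_p$. That is, for $\phi$ with compact support in
the interior of $L\Delta$,
\begin{equation}\label{area}
\int_{\R^2}\phi(\nabla R(b))\,db=\int\phi\,d\mu=\pi^2\int\phi(s)\,ds+\sum_p\phi(p)A_p .
\end{equation}
Normalizing the weights changes $\sigma$ by an affine function. For normalized
weights $\sigma$ vanishes at the corners, so $\sigma\le0$.

\subsection{The spectral transform}
The positive edge weights on $\cH_L$, modulo gauge transformations, form a
multiplicative group of dimension $L^2+1$. A {\bf leaf} is a level set of the
zigzag weights. It is a coset of a subgroup of dimension $2g$. We use three
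results.

\begin{itemize}
\item[(S1)] The group has a Poisson structure which is constant in logarithmic
coordinates and whose symplectic leaves are these leaves \cite{GK}. So Liouville
measure on a leaf is Haar measure.
\item[(S2)] The kernel of the Kasteleyn matrix defines a divisor on the curve,
with one point $(z_p,w_p)$ on the real oval that bounds each hole. If the zigzag
weights in each family are distinct, the curve and this divisor identify the leaf
with the set of all Harnack curves with the given boundary coefficients, together
with one point on each compact oval \cite{KO}.
\item[(S3)] Under this identification the symplectic form is a fixed multiple of
$\sum_pd\log z_p\wedge d\log w_p$. This is the theorem of George and Inchiostro
\cite{GI} that, for the honeycomb graph, the spectral transform is a birational
isomorphism with the Beauville system, written in the usual Darboux coordinates
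of that system \cite{Hur}.
\end{itemize}

\subsection{Convex functions}
The following facts about convex functions in the plane can be found in
\cite{Fig}.

\begin{itemize}
\item[(C1)] If $v$ is within $h$ of an affine function $\ell$ on
$\mathcal B(s,4\rho)$, then on $\mathcal B(s,3\rho)$ we have
$|\nabla(v-\ell)|\le Ch/\rho$ and $\int\tr D^2v\le Ch$.
\item[(C2)] If $v$ vanishes on the boundary of a bounded convex set $E$, then
$|v(s)|^2\le C\operatorname{dist}(s,\partial E)\diam(E)\MA(v)(E)$ (Alexandrov's
estimate).
\item[(C3)] $\MA(v+v')\ge\MA(v)+\MA(v')$. If $v=v'$ on the boundary and
$\MA(v)\ge\MA(v')$, then $v\le v'$.
\item[(C4)] If $\MA(v)\ge c\Leb$ on an open set, then $v$ is strictly convex
there.
\end{itemize}

We note two consequences. First, suppose that two curves have the same boundary
coefficients. Let $v$ vanish on $\partial(L\Delta)$ and have Monge--Amp\`ere
measure $\sum|A_p-A'_p|\delta_p$. By (C3), $|\sigma-\sigma'|\le-v$, so by (C2)
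\begin{equation}\label{stable}
\sup|\sigma-\sigma'|\le CL\Big(\sum_p|A_p-A'_p|\Big)^{1/2}.
\end{equation}
Second, if $\sigma$ is within $h$ of an affine function on a convex set $E$, then
\begin{equation}\label{volume}
|E|\le Ch .
\end{equation}
Indeed, apply (C1) in coordinates in which the John ellipse of $E$ is round. The
concentric ellipse of half the size has $\mu$-measure at most $Ch^2/|E|$, while
$\mu\ge\pi^2\Leb$.

\section{The law of the areas}\label{areas}

\begin{lemma}\label{liouville}
On every leaf, the image of Haar measure under the map $A=(A_p)$ is a multiple of
Lebesgue measure on $[0,\infty)^g$.
\end{lemma}

\begin{proof}
Suppose first that the zigzag weights in each family are distinct. The curves
with a closed hole are singular and come from a null subset of the leaf. On the
rest of the leaf, (S2) and (A3) give coordinates $(A,t)$, where
$t_p\in\R/\Z$ parametrizes the boundary of hole $p$. Put $x_p=\log|z_p|$ and
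$y_p=\log|w_p|$. These depend only on $A$ and $t_p$. By (S1) and (S3), Haar
measure is a fixed multiple of
$$\bigwedge_pdx_p\wedge dy_p=\pm\det\big(n_{pq}(A,t_p)\big)\,dA\,dt,\qquad
n_{pq}=\frac{\partial x_p}{\partial A_q}\frac{\partial y_p}{\partial t_p}
-\frac{\partial y_p}{\partial A_q}\frac{\partial x_p}{\partial t_p}.$$
The determinant has constant sign, because the form is nondegenerate. Its row $p$
involves only $t_p$, so we may integrate row by row. The integral
$\int n_{pq}\,dt_p$ is the rate at which the oval $p$ sweeps out area when $A_q$
varies. It equals $\pm\partial A_p/\partial A_q=\pm\delta_{pq}$. This proves the
lemma for such leaves, with the same multiple for all of them.

The general case follows by continuity, provided that the weights stay in a
compact set when the zigzag weights and the areas do. To check this, choose a
gauge in which the product of all edge weights is $1$. By (A3) the coefficients
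of $P$ are bounded, so every matching has bounded weight. The complement of a
matching is a union of two matchings, so these weights are also bounded below.
Their ratios determine the gauge class.
\end{proof}

\begin{proof}[Proof of Theorem \ref{law}]
The vector $(a_x)$ has density proportional to $\prod a_x^\theta e^{-a_x}$ with
respect to Haar measure on $(0,\infty)^{L^2}$. Consider the subgroup which
multiplies strip $j$ by $\lambda_j>0$. Its elements with $\prod\lambda_j=1$ are
exactly the gauge transformations that fix the weights of types $1$ and $2$. The
remaining direction is the rescaling of all the $a_x$.

Modulo this subgroup, $a$ is therefore the gauge class of the normalized weights.
Such classes satisfy $\prod a_x=1$ and have weight $1$ on every zigzag of the
third family. These are conditions on the zigzag weights. They define a subgroup
of dimension $L^2-L$, which is also the dimension of the quotient. So the
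quotient is a union of leaves, indexed by the row and column products.

Integrating over the $\lambda_j$ and using (\ref{S}), we find that the class of
$a$ has density proportional to
$$\prod_xa_x^\theta\prod_j\int_0^\infty\lambda^{\theta L}e^{-\lambda S_j}
\frac{d\lambda}\lambda=\Gamma(\theta L)^L\,S^{-\theta L}\prod_xa_x^\theta .$$
The last product is $1$ for normalized weights. On a leaf $S$ is a function of
$A$, by (\ref{S}) and (A3). Now apply Lemma \ref{liouville}.
\end{proof}

Lemma \ref{liouville} can be checked by hand when $L=3$ and all zigzag weights
are $1$. The leaf then consists of the weights $a_x=\alpha_{x_1-x_2}$ with
$\alpha_0\alpha_1\alpha_2=1$. Up to signs,
$P=(1+z+w)^3-(\alpha_0+\alpha_1+\alpha_2)^3zw$. The substitution
$z=\alpha_1/\alpha_0$, $w=\alpha_2/\alpha_0$ is linear in logarithmic
coordinates, and it maps a level curve of $\alpha_0+\alpha_1+\alpha_2$ onto the
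corresponding oval. The area of the hole is three times the area enclosed by the
level curve.

\section{Local statistics of the areas}\label{locstat}

In this section the weights are normalized. We fix the zigzag weights, assume
that all holes are open, and study
$$U(A)=\theta L\log S(A).$$

\subsection{Harmonic functions}
One half of the spectral curve is a finitely connected Riemann surface. By (A2)
we may identify it with the interior of $L\Delta$ minus the integer points. The
oval around hole $p$ collapses to the point $p$, and the remaining real component
corresponds to $\partial(L\Delta)$. The forms $d\log z$ and $d\log w$ are
holomorphic. By (A2) this means that the Dirichlet form of the surface is
$\pi^{-1}$ times
\begin{equation}\label{energy}
\cE(f,\phi)=\int\nabla f\cdot\cof(D^2\sigma)\nabla\phi\,ds
=\int(\nabla f)(\nabla R(b))\cdot\nabla(\phi\circ\nabla R)(b)\,db ,
\end{equation}
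where $\cof$ denotes the cofactor matrix.

Call a continuous function $f$ of locally finite energy {\bf harmonic} on an open
subset of $L\Delta$ if $\cE(f,\phi)=0$ for all $\phi$ of finite energy and
compact support there. On the surface, $f$ is then harmonic in the usual sense,
and it is constant on each compact oval, with zero flux through it. Such
functions obey the maximum principle. There is a positive symmetric Green's
function $G(s,s')$, which vanishes on the boundary and satisfies
$\cE(G(\cdot,s'),\phi)=\phi(s')$.

Integrate by parts in the last expression in (\ref{energy}), using that
$\nabla\sigma(\nabla R(b))=b$ on the amoeba. This shows that affine functions are
harmonic and that
\begin{equation}\label{super}
\cE(-\sigma,\phi)=2\int\phi\,d\mu .
\end{equation}

The next lemma is a planar form of the Harnack inequality for the linearized
Monge--Amp\`ere equation \cite{CG}. We prove it by the classical length--area
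method.

\begin{lemma}\label{harnack}
Suppose that $\sigma$ is within $K\rho^2$ of an affine function on
$\mathcal B(s,4\rho)$. If $f>0$ is harmonic on this disc, then
$\sup f\le e^{CK}\inf f$ on $\mathcal B(s,\rho)$.
\end{lemma}

\begin{proof}
By (C1), $\int\tr D^2\sigma\le CK\rho^2$ on $\mathcal B(s,3\rho)$. Let $\chi$ be
supported in that disc and equal to $1$ on $\mathcal B(s,2\rho)$, with
$|\nabla\chi|\le C/\rho$. Testing $f$ against $\chi^2/f$ shows that the energy of
$\log f$ in $\mathcal B(s,2\rho)$ is at most $4\cE(\chi,\chi)\le CK$.

Since $\det D^2\sigma=\pi^2$ almost everywhere, the smaller eigenvalue of
$\cof(D^2\sigma)$ is at least $\pi^2/\tr D^2\sigma$. The Cauchy--Schwarz
inequality gives
$$\int_{\mathcal B(s,2\rho)}|\nabla\log f|\le CK\rho .$$
So $\log f$ oscillates by at most $CK$ on some circle about $s$ with radius
between $\rho$ and $2\rho$. The maximum principle finishes the proof.
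\end{proof}

\subsection{The derivative of $U$}
Put $d(s)=L-s_1-s_2$ and $s_T=\nabla R(T,T)$.

\begin{lemma}\label{derivative}
As $T\to\infty$ we have $d(s_T)\downarrow0$ and
$$\frac{\partial U}{\partial A_p}=\lim_{T\to\infty}\theta L\,\frac{G(s_T,p)}{d(s_T)} .$$
\end{lemma}

\begin{proof}
Let a dot denote $\partial/\partial A_p$. Only the interior coefficients of $P$
vary, and $\dot R$ is the mean of $\operatorname{Re}(\dot P/P)$ over the torus.
As in \cite{KO}, a residue computation expresses $\dot R$ on the amoeba as a
multiple of the imaginary part of an integral of the holomorphic form
$\dot P\,dz/(zw\,\partial_wP)$. It is constant on each hole and zero on the
unbounded components of the complement.

So $\dot R=u\circ\nabla R$ on the amoeba, where $u$ is continuous, has finite
energy and vanishes on the boundary. Differentiating (\ref{area}) gives
$$\cE(u,\phi)=\int\nabla\dot R\cdot(\nabla\phi)(\nabla R)\,db=\phi(p).$$
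Hence $u=G(\cdot,p)$.

Now view (\ref{top}) as a polynomial in $\zeta=1/z$, with $|u|=1$. For large $T$,
the only root that can lie in the disc $|\zeta|<e^{-T}$ is
$\zeta_0(u)=(1+u)^Lh(u)$, for $u$ near $-1$. Here $h$ is analytic and
$|h(-1)|=1/S$. The mean of $\log|1+u|$ is zero, so Jensen's formula gives
$$R(T,T)=LT+\frac1{2\pi}\int_{|u|=1}\log^+\frac{e^{-T}}{|\zeta_0(u)|}\,|du| .$$
Let $I_T$ be the length, divided by $2\pi$, of the small arc on which the
integrand is positive. Differentiating in $T$ gives $d(s_T)=I_T$. Differentiating
in $A_p$ gives $\dot R(T,T)=I_T(\dot S/S+o(1))$.
\end{proof}

\subsection{Regular points}
Let $D_1\subset D_2\subset D$ be concentric discs whose radii are in the ratio
$1:2:3$. Choose $c_0>0$ so that the $4c_0$-neighborhood of $D$ lies in $\Delta$.
Call an integer point $p\in LD_1$ {\bf regular} if $\sigma\ge-KL^2$ on $L\Delta$,
and if $\sigma$ has a supporting affine function $\ell$ at $p$ with
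\begin{equation}\label{regular}
\sigma(s)-\ell(s)\le K|s-p|^2\qquad\text{for }1\le|s-p|\le c_0L .
\end{equation}

\begin{lemma}\label{most}
For a suitable constant $K$, with probability $1-o(1)$ at least nine tenths of
the integer points of $LD_1$ are regular.
\end{lemma}

\begin{proof}
We have $0\ge\sigma\ge-R(0)\ge-F(0)$. By (\ref{crude}) and the law of large
numbers, $|\sigma|\le CL^2$ with probability $1-o(1)$. On this event the measure
$\tr D^2\sigma$ has mass at most $CL^2$ on the $3c_0L$-neighborhood of $LD$.

Let $K'$ be a large constant. By the Hardy--Littlewood maximal inequality, for
nine tenths of the points $p$ this measure gives mass at most $K'\rho^2$ to
$\mathcal B(p,\rho)$ for all $1\le\rho\le2c_0L$. The mean of $\sigma-\ell$ on the
circle of radius $\rho$ is a convex function of $\rho$, and its derivative is
this mass divided by $2\pi\rho$. So that mean is at most $CK'\rho^2$. Since
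$\sigma-\ell$ is convex and nonnegative, (\ref{regular}) follows.
\end{proof}

We fix this $K$ from now on. For a radius $r$, let
$$N_p=\Z^2\cap\mathcal B(p,r),\qquad m_p=\sum_{q\in N_p}A_q .$$
Let $\mathcal F_p$ be generated by the zigzag weights and the areas outside
$N_p$. If $p$ is regular and $1\le r\le c_0L/4$, then (C1) gives
$m_p\le C_1r^2$ for a constant $C_1$.

\begin{prop}\label{local}
There are constants $\gamma,c_1>0$ with the following property. Put $r=L^\gamma$.
For each integer point $p\in LD_1$ there is an event $\Gamma_p\in\mathcal F_p$,
containing the event that $p$ is regular, such that uniformly in $p$:
\begin{enumerate}
\item[(a)] $\P(\Gamma_p\cap\{m_p\le c_1r^2\})=o(1)$;
\item[(b)] on $\Gamma_p\cap\{m_p\le C_1r^2\}$, the conditional law of
$(A_q)_{q\in N_p}$ given $\mathcal F_p$ and $m_p$ is within $o(1)$, in total
variation, of the uniform law on the simplex.
\end{enumerate}
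\end{prop}

\begin{proof}
We shall take $\gamma\le1/4$. Let $\Gamma_p$ be the event that some choice of the
areas in $N_p$, with sum at most $L^{2/3}$, makes $p$ regular. Assume $\Gamma_p$,
and consider {\it any} positive areas in $N_p$ with sum at most $L^{2/3}$. By
(\ref{stable}), the resulting $\sigma$ is within $CL^{4/3}$ of one for which $p$
is regular. So $|\sigma|\le CL^2$, and $\sigma$ is within $C\rho^2$ of an affine
function on $\mathcal B(p,\rho)$ whenever $L^{2/3}\le\rho\le c_0L$.

For large $T$ the function $\omega_T=\theta L\,G(s_T,\cdot)/d(s_T)$ is positive
and harmonic on $\mathcal B(p,c_0L)$. We first bound it from above. Let
$E=\mathcal B(p,c_0L/4)$ and $u=\int_EG(\cdot,s')\,ds'$. By (\ref{super}), the
bound $\sigma\le0$ and the maximum principle,
$$2\pi^2u\le-\sigma\le CL^2 .$$
The function $d$ is harmonic and nonnegative, and $d\ge cL$ on $E$. The function
$u$ is harmonic off $\overline E$ and vanishes on the boundary. Hence $u\le CLd$
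everywhere, and
$$\int_E\omega_T=\theta L\,\frac{u(s_T)}{d(s_T)}\le CL^2 .$$
Lemma \ref{harnack} now gives $\omega_T\le C$ on $E$.

Next, apply Lemma \ref{harnack} to $\omega_T$ minus its infimum over
$\mathcal B(p,4\rho)$. The oscillation of $\omega_T$ drops by a fixed factor from
this disc to $\mathcal B(p,\rho)$. We may repeat this until $\rho$ reaches
$L^{2/3}$. By Lemma \ref{derivative} there is a constant $\beta>0$, independent
of $\gamma$, such that
\begin{equation}\label{linear}
0\le\frac{\partial U}{\partial A_q}\le C,\qquad
\Big|\frac{\partial U}{\partial A_q}-\frac{\partial U}{\partial A_{q'}}\Big|
\le CL^{-\beta}\qquad(q,q'\in N_p).
\end{equation}
Set $\gamma=\min(\beta,1)/4$.

By Theorem \ref{law}, the conditional density of the areas in $N_p$ is
proportional to $e^{-U}$. On a simplex $\{m_p=m\}$ with $m\le C_1r^2$, the second
bound in (\ref{linear}) shows that $U$ varies by at most $CL^{-\beta}r^2=o(1)$.
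This proves (b).

For (a), condition also on the ratios $A_q/m_p$, and put $N=|N_p|$. Then $m_p$
has density proportional to $m^{N-1}e^{-U}$, and $0\le\partial_mU\le C$ for
$m\le N$. The conditional probability that $m_p\le\varepsilon N$ is therefore at
most $(\varepsilon e^C)^N$. Take $\varepsilon=e^{-C-1}$.
\end{proof}

The uniform law on the simplex is the law of
\begin{equation}\label{simplex}
A_q=m_p\,\frac{X_q}{\sum_{q'\in N_p}X_{q'}},
\end{equation}
where the $X_q$ are independent standard exponential variables.

\section{The variance of the winding}\label{variance}

We return to the original weights. Condition (\ref{regular}) is unaffected, since
it is invariant under adding an affine function to $\sigma$.

\subsection{The free energy and the Ronkin function}
The identity (\ref{area}) concerns $R$, whereas the winding is the gradient of
$F$. We first compare the two functions.

\begin{lemma}\label{FR}
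For every $b$,
$$0\le F(b)-R(b)\le C+C\sum_{i=1}^2\int_\R e^{-|t|}\,
|\partial_iR(b+te_i)-\partial_iR(b)|\,dt .$$
In particular $F-R\le CL$.
\end{lemma}

\begin{proof}
The lower bound holds because $|P|\le e^{F(b)}$ on the torus.

Let $f$ be a polynomial in one variable, and let $n(t)$ be the number of its
roots of modulus less than $e^t$. Factoring $f$ shows that, on the circle
$|\zeta|=e^{t_0}$, the function $\log|f|$ exceeds its mean by at most
$$\int\log(1+e^{-|t|})\,dn(t_0+t)\le\int e^{-|t|}\,|n(t_0+t)-n_0|\,dt .$$
Here $n_0$ is an arbitrary constant, and we have integrated by parts.

Take $f=P(z,\cdot)$ with $|z|=e^{b_1}$. The mean of $n(t)$ over $\arg z$ is
$\partial_2R(b_1,t)$. For almost every $t$, (A1) shows that $n(t)$ takes at most
two consecutive values as $\arg z$ varies. So $n(t)$ is within $1$ of
$\partial_2R(b_1,t)$. The same holds with the variables exchanged.

Now start from $e^{F(b)}\le2\max|P(\pm e^{b_1},\pm e^{b_2})|$, and average first
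over $\arg w$ and then over $\arg z$.
\end{proof}

Call a point $p$ {\bf good} if it is regular and if $\mu(Q)\le C_2|Q|$ for every
square $Q\subset\mathcal B(p,r)$ of side $r^{1/4}$. By Proposition \ref{local}(b)
and (\ref{simplex}), we can fix $C_2$ so that the probability that $p$ is regular
but not good is $o(1)$.

\begin{lemma}\label{compare}
There are constants $\delta,\alpha\in(0,1)$ such that, if $p$ is good and $\phi$
is smooth and supported in $\mathcal B(p,\delta r)$, then
$$\Big|\int\phi(\nabla F(b))\,db-\int\phi\,d\mu\Big|\le Cr^{3-\alpha}\|D^2\phi\|_\infty .$$
\end{lemma}

\begin{proof}
Translate $s$ and $b$, and add constants, so that $p=0$ and $\ell=0$. Make the
same changes in $F$ and in $R$. By (\ref{regular}) the set $\{\sigma\le h\}$
contains a disc of radius $\sqrt{h/K}$, for $K\le h\le cL^2$. By (\ref{volume})
its area is at most $Ch$, so its diameter is at most $C\sqrt h$. It follows that
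\begin{equation}\label{quadratic}
c|s|^2\le\sigma(s)\le C|s|^2,\qquad c|b|^2\le R(b)\le C|b|^2
\end{equation}
when $|s|$ and $|b|$ lie between $C$ and $cL$. The second pair of bounds follows
from the first by duality.

We next show that $\nabla R$ has no steep ridges, by Caffarelli's argument with
sections \cite{Caf}. Let $\delta'$ be a small constant and let $|b|\le2\delta'r$.
Put
$$E_h=\{s:\sigma(s)-b\cdot s+R(b)\le h\},\qquad r^{3/2}\le h\le(\delta'r)^2 .$$
By (\ref{quadratic}), $E_h\subset\mathcal B(0,r/2)$, and the function defining
$E_h$ is $Cr$-Lipschitz on $\mathcal B(0,r)$. So $E_h$ contains a disc of radius
$cr^{1/2}$. Since $p$ is good, $\mu(E_h)\le C|E_h|$. By (\ref{volume}) we get
$\mu(E_h)|E_h|\le Ch^2$.

Apply (C2) in coordinates in which the John ellipse of $E_h$ is the unit disc. In
these coordinates, every point of $E_{h/2}$ is at distance at least $c$ from
$\partial E_h$. Therefore $\diam E_{h/2}\le(1-c)\diam E_h$. Iterating gives
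$\diam E_{r^{3/2}}\le Cr^{1-\alpha}$ for some $\alpha\in(0,1)$.

If $|b'-b|\le cr^{1/2}$, then both $\nabla R(b)$ and $\nabla R(b')$ lie in
$E_{r^{3/2}}$. Since $r$ is a power of $L$, Lemma \ref{FR} now yields
\begin{equation}\label{close}
0\le F-R\le Cr^{1-\alpha}\qquad\text{on }\mathcal B(0,2\delta'r).
\end{equation}

Let $F_t=R+t(F-R)$ for $0\le t\le1$. These functions are convex. By
(\ref{quadratic}) and (\ref{close}) we can choose $\delta$ so that
$|\nabla F_t(b)|\le\delta r$ implies $|b|\le\delta'r$. An integration by parts
gives
$$\frac d{dt}\int\phi(\nabla F_t)\,db
=-\int(F-R)\,\tr\big(D^2\phi(\nabla F_t)\,D^2F_t\big)\,db .$$
By (C1), $\int\tr D^2F_t\le Cr^2$ on $\mathcal B(0,\delta'r)$. The lemma follows
from (\ref{close}) and (\ref{area}).
\end{proof}

\begin{lemma}\label{localize}
With probability $1-o(1)$, every $b$ with $\nabla F(b)\in LD_2$ satisfies
$\nabla\bar F(b)\in LD$.
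\end{lemma}

\begin{proof}
It suffices to prove this along a subsequence on which the convex functions
$B\mapsto L^{-2}\bar F(LB)$ converge locally uniformly to some $f$. Resampling
$a_x$ changes $F(b)$ by at most the change in $\log a_x$. The Efron--Stein
inequality therefore gives $\Var F(b)\le CL^2$. So $L^{-2}F(LB)$ converges to $f$
locally uniformly in probability. By Lemma \ref{FR}, so does $L^{-2}R(LB)$.
Passing to a further subsequence, we may assume almost sure convergence.

The Legendre transforms then converge in the interior of $\Delta$. Hence the
Legendre transform of $f$ has Monge--Amp\`ere measure at least $\pi^2\Leb$ there,
and by (C4) it is strictly convex there.

Suppose that $\nabla F(LB_L)/L\to s\in\overline{D_2}$. By (\ref{crude}) the $B_L$
are bounded, and we may assume that $B_L\to B$. Then $s\in\partial f(B)$, and
strict convexity gives $\partial f(B)=\{s\}$. Therefore
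$\nabla\bar F(LB_L)/L\to s\in D$.
\end{proof}

\subsection{The lower bound}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\xi=\nabla F-\nabla\bar F$, so that
$\Var\langle W\rangle_B=\E|\xi(LB)|^2$. For an integer point $p\in LD_1$, define
$$Y_p=\int|\xi(b)|^2\,db ,$$
where the integral is over those $b$ for which $\nabla F(b)$ or $\nabla\bar F(b)$
lies in $\mathcal B(p,r)$. We will show that $Y_p\ge cr^2\log r$ with probability
bounded below, on average over $p$.

Put $\lambda=\delta r$ and $n=r^{\alpha/4}$. Fix a smooth real function
$\chi\not\equiv0$ supported in $\mathcal B(0,1/2)$. For $k\in\Z^2$ with
$1\le|k|\le n$, set
$$\phi_k(s)=\chi\Big(\frac{s-p}\lambda\Big)e^{2\pi ik\cdot(s-p)/\lambda},\qquad
V_k=\sum_q\phi_k(q)A_q ,$$
$$v_k=\int\phi_k(\nabla\bar F)\,db-\pi^2\int\phi_k\,ds .$$
The numbers $v_k$ are not random. We estimate
$$\Sigma_p=\sum_{1\le|k|\le n}\frac{|V_k-v_k|^2}{|k|^2}$$
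in two ways.

{\it The sum $\Sigma_p$ is large.} Suppose that the areas in $N_p$ have the law
(\ref{simplex}), with $c_1r^2\le m_p\le C_1r^2$. Let $\bar\phi_k$ be the mean of
$\operatorname{Re}\phi_k$ over $N_p$. Then
$$\operatorname{Re}V_k-m_p\bar\phi_k=\frac{m_p}{\sum X_q}
\sum_{q\in N_p}\big(\operatorname{Re}\phi_k(q)-\bar\phi_k\big)X_q .$$
The coefficients in the last sum are bounded, and the sum of their squares is of
order $r^2$, uniformly in $k$. By the Berry--Esseen theorem there is a constant
$\varepsilon>0$ such that $|V_k-v_k|\le\varepsilon r$ has probability at most
$1/8$, for all $k$ and all large $L$.

By Markov's inequality, with probability at least $3/4$ the remaining values of
$k$ carry at least half of the total weight $\sum|k|^{-2}\ge c\log n$. Together
with Proposition \ref{local}, this gives
\begin{equation}\label{large}
\P\big(p\text{ is good and }\Sigma_p\ge cr^2\log r\big)\ge
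\P(p\text{ is regular})-\tfrac14-o(1).
\end{equation}

{\it The sum $\Sigma_p$ is controlled by $Y_p$.} Suppose that $p$ is good. We
have $\|D^2\phi_k\|_\infty\le Cn^2/r^2$. By Lemma \ref{compare} and Taylor's
formula,
\begin{align*}
V_k-v_k&=\int\big(\phi_k(\nabla F)-\phi_k(\nabla\bar F)\big)\,db+O(r^{1-\alpha/2})\\
&=\int(\nabla\phi_k)(\nabla F)\cdot\xi\,db+O(r^{1-\alpha/2})+O(n^2r^{-2}Y_p).
\end{align*}
We used that the Taylor remainder vanishes unless $\nabla F$ or $\nabla\bar F$
lies in the support of $\phi_k$. Call the last integral $T_k$.

Let $\nu$ be the image of $db$ under $\nabla F$, restricted to
$\mathcal B(p,\lambda/2)$. Lemma \ref{compare}, applied to bump functions, shows
that $\nu(Q)\le C|Q|$ for every square $Q$ of side $\lambda/n$. It follows that
for every $f$,
$$\sum_{|k|\le n}\Big|\int e^{2\pi ik\cdot s/\lambda}f\,d\nu\Big|^2
\le C\lambda^2\int|f|^2\,d\nu .$$
This is the large sieve inequality. It is dual to the fact that, for a
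trigonometric polynomial of degree $n$, the sum over such squares of $|Q|$ times
the maximum of its squared modulus is at most $C$ times its squared $L^2$ norm.

Now $\nabla\phi_k$ is $e^{2\pi ik\cdot(s-p)/\lambda}$ times
$(\nabla\chi+2\pi ik\chi)/\lambda$. Apply the inequality to the components of the
conditional mean of $\xi$ given $\nabla F$, multiplied by $\chi$ or by a
derivative of $\chi$. We obtain
$$\sum_{1\le|k|\le n}\frac{|T_k|^2}{|k|^2}\le CY_p .$$
If $Y_p\le r^2\log r$, then both error terms above are $O(r^{1-\alpha/2})$, and so
$\Sigma_p\le CY_p+o(r^2)$. In either case, on the event in (\ref{large}) we have
$Y_p\ge cr^2\log r$.

{\it Summation over $p$.} Let $\Omega$ be the event in Lemma \ref{localize}.
There are at least $cL^2$ integer points in $LD_1$. By Lemma \ref{most} and
(\ref{large}),
$$\E\Big(1_\Omega\sum_pY_p\Big)\ge cL^2r^2\log r .$$
On the other hand each $b$ contributes to at most $Cr^2$ of the $Y_p$. On $\Omega$
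it contributes only if $\nabla\bar F(b)\in LD$. Therefore
$$\E\Big(1_\Omega\sum_pY_p\Big)\le Cr^2\int_{LO_L}\E|\xi(b)|^2\,db
=Cr^2L^2\int_{O_L}\Var\langle W\rangle_B\,dB .$$
Since $\log r=\gamma\log L$, the theorem follows.
\end{proof}

The spectral curve records only the longest wavelength of the height function on
each torus. To reach the $\log^2n$ law one would have to show that the same
fluctuation appears at every smaller scale inside a single large sample. That
step remains open.

\end{document}
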